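\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{\Alph{assumption}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ind}[1]{\mathbb{I}_{\{#1\}}}
\newcommand{\vl}{\underline{v}}
\newcommand{\vh}{\overline{v}}
\newcommand{\bh}{\overline{b}}
\newcommand{\Err}{\operatorname{Err}}

\title{Self-Enforcing Bidding Rings Gain Nothing\\ in First-Price Auctions, Even with Side Payments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

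\begin{abstract}
We study a bidding ring that collects reports from its members, arranges side payments that depend on the reports, and privately recommends bids, but cannot control the bids. Lopomo, Marx and Sun (2011) proved that such a ring gains nothing at a first-price auction with two symmetric bidders and two possible values, and gave numerical evidence that this holds more widely. We prove it for any number of bidders, any reserve price and rings of any size, in two standard models of independent private values: heterogeneous bidders with continuous positive densities on a common interval, and symmetric bidders with an arbitrary bounded distribution. In both, every self-enforcing ring produces the competitive price distribution, gives almost every type its competitive auction payoff, and has side payments that amount to lump sums. In particular, mediated cheap talk cannot support collusion. The conclusion is robust to small bid increments and small incentive violations, but it can fail under arbitrarily weak correlation of values.
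\end{abstract}

\section{Introduction}\label{sec:intro}

The classical theory of bidding rings shows that a cartel at a second-price auction can remove all competition among its members \citep{gm87}. Its highest-value member bids his value, so nobody else in the ring wants to outbid him. At a first-price auction, however, the designated winner must bid low, which invites his partners to cheat. The optimal first-price cartels of \citet{mm92} therefore rely on some means of enforcing bids.

A ring without enforcement still has considerable freedom. It can pay members for reporting low values, punish such reports by making others bid aggressively, and randomize its advice so that a would-be cheater does not know which bid to beat. \citet{mm07} showed that these tools cannot remove all competition within the ring. The remaining question is whether they achieve anything at all. \citet{lms11} proved that they do not for two symmetric bidders with two possible values, and supported the same answer numerically in some richer environments. To our knowledge, the question has remained open even for two bidders with uniformly distributed values.

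We answer it by a potential argument, one step of which (Lemma~\ref{lem:low}(ii)) adapts an idea that \citet{of26} use for market making. They control every correlated equilibrium of a discontinuous pricing game by comparing its prices with a monotone competitive response, and by deriving a contradiction from a one-sided deviation at an extreme supported price. With private values, a ring might distort only intermediate prices. We show that any such distortion propagates down to the lowest price, where one-sided deviations rule it out.

\paragraph{Contributions.} All results allow any number of bidders, any reserve price, and rings that contain only some of the bidders. None requires budget balance or participation constraints.
\begin{itemize}
\item \textbf{Heterogeneous Bidders (Section~\ref{sec:het}):} If values have continuous positive densities on a common interval, then under every self-enforcing ring the winner and the price are almost surely those of the Bayes--Nash equilibrium. Expected side payments do not depend on a bidder's value.
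\item \textbf{Arbitrary Symmetric Distributions (Section~\ref{sec:sym}):} For identically distributed values, with atoms and gaps allowed, every self-enforcing ring allocates the item to a highest-value bidder and yields the competitive price distribution and interim payoffs.
\item \textbf{Bid Increments and Learning (Section~\ref{sec:grid}):} If bids lie on a grid of size $\Delta$ and incentives hold up to $\delta$, the effect of a ring vanishes as $\Delta,\delta\to0$, uniformly over all rings and however large their side payments. A guarantee for learning bidders follows.
\end{itemize}

\subsection{Technical Challenges}

\begin{itemize}
\item \textbf{Joint Deviations:} Truth-telling alone permits collusion \citep{mm92}, and so does obedience alone \citep{av15,bbm17}. We need deviations that combine lying with disobedience. Ours imitate a random lower type and then refuse to bid below a fixed floor.
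\item \textbf{Transfers and Misallocation:} Side payments can offset the gain from a lie, and the ring may misallocate the item, so revenue equivalence gives no conclusion. We combine pricing errors, side payments and misallocation into one potential. The unknown price distribution cancels from its derivative.
\item \textbf{A Singular Boundary:} The potential is normalized by quantities that vanish at the lowest price. We must show that any distortion would make it grow faster there than the incentive constraints allow.
\end{itemize}

\subsection{Related Work}

\paragraph{Bidding Rings.} Our rings are the bid coordination mechanisms of \citet{mm07}, and the closest result is the linear programming analysis of \citet{lms11}. Profitable first-price rings are known when the model is enriched, for instance with penalties for disobedience \citep{osw24} or with an uncertain number of participants \citep{ltbs02}.

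\paragraph{Mediated Communication.} Without side payments, our solution concept is communication equilibrium \citep{my82,fo86}. \citet{pa23} proves that communication does not affect payoffs in two-bidder all-pay auctions without a reserve price, and that it can do so with more bidders or a reserve. \citet{dm26} characterize when mediation matters in symmetric linear-quadratic games, a class that excludes auctions. \citet{av15} and \citet{bbm17} study first-price auctions in which information is supplied without being elicited. Raising every recommendation below a floor up to that floor is the \emph{uniform upward deviation} of \citet{bbm17}, and randomizing one's report is also a familiar device. What we add is their combination along the competitive bid function, and the resulting potential.

\paragraph{Correlated Play and Learning.} Extreme-price arguments determine the correlated equilibria of complete-information Bertrand games \citep{js15} and first-price auctions \citep{fln16}. \citet{of26} develop them for two-sided quotes, and we also follow their route from grid games to learning. For symmetric Bayesian first-price auctions, \citet{ab25} give conditions for uniqueness of symmetric coarse correlated equilibria, and \citet{bu26} give numerical evidence for a refinement suited to gradient learners. In these two works, recommendations carry no information about rivals' values, and there are no transfers. Those are the two instruments of a ring.

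\section{Model}\label{sec:model}

One item is offered to risk-neutral bidders $i\in\mathcal N:=\{1,\dots,N\}$, with $N\ge2$. Their values $V_i$ are independent, with distribution functions $F_i$ and supports $\mathcal V_i\subseteq[0,1]$. The reserve price is $r\in[0,1)$. Each bidder chooses an action in $\mathcal B_0:=\{\bot\}\cup[r,1]$, where $\bot$ means abstaining and ranks below every bid. For a tick size $\Delta>0$ dividing $1-r$, we also consider the action set $\mathcal B_\Delta:=\{\bot,r,r+\Delta,\dots,1\}$.

The highest bid wins and is paid, and ties are broken uniformly. We write $w$ for the winner and $P$ for the price, and set $w:=0$ and $P:=r$ if everyone abstains. An \emph{outcome} is a joint law of $(V_1,\dots,V_N,w,P)$ with the given law of values, $P\in[r,1]$, and $P=r$ on $\{w=0\}$. For an outcome, let
\begin{gather*}
X_i(t):=\PP(w=i\mid V_i=t),\qquad U_i(t):=\E[(t-P)\ind{w=i}\mid V_i=t],\\
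H(c):=\PP(P\le c),\qquad H_i(c):=\PP(w=i,\,P\le c),\qquad I(c):=\E(c-P)^+=\int_r^cH .
\end{gather*}
We abbreviate $\E[Z\,\mathbb I_E]$ to $\E[Z;E]$. We work under either of two assumptions. In both, all supports have the same minimum $\vl$ and maximum $\vh$. We put $\ell:=\max\{r,\vl\}$ and exclude the degenerate case $\vh\le\ell$.

\begin{assumption}[Heterogeneous Bidders]\label{ass:het}
Each $F_i$ has support $[\vl,\vh]$ and a density $f_i$ that is continuous and positive on $[\vl,\vh]$.
\end{assumption}

\begin{assumption}[Symmetric Bidders]\label{ass:sym}
All $F_i$ equal the same, otherwise arbitrary, distribution $F$.
\end{assumption}

\paragraph{Ring Mechanisms.} Each bidder privately reports a value $t_i\in\mathcal V_i$. The ring draws an action profile from a probability kernel $\pi(\cdot\mid t_1,\dots,t_N)$ and tells each bidder his own component. It also charges fees, of either sign, which may depend on all reports and on its randomization, but not on the bids actually submitted. Let $\tau_i(t)$ be bidder $i$'s expected fee when he reports $t$ and the others are truthful. We assume that $\tau_i$ is bounded and Borel. Adding a constant to $\tau_i$ changes no incentive, so we normalize
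\[
\inf_{t\in\mathcal V_i}\tau_i(t)=0 .
\]
Thus $\tau_i(V_i)=0$ almost surely means that bidder $i$'s original expected fee is a lump sum.

Let $u_i(v;t,\sigma)$ be bidder $i$'s expected auction payoff when his value is $v$, he reports $t$ and plays $\sigma(b)$ on recommendation $b$, and the others are truthful and obedient. By independence, the law of the recommendations depends on $t$ but not on $v$. His best net payoff is
\[
W_i(v):=\sup_{t,\sigma}\,\bigl(u_i(v;t,\sigma)-\tau_i(t)\bigr),\qquad v\in[0,1],
\]
where $\sigma$ ranges over Borel maps. This is a supremum of affine functions with slopes in $[0,1]$, so it is $1$-Lipschitz. The normalization and the option to abstain give $0\le W_i\le1$. The \emph{outcome of the mechanism} is that of truthful, obedient play, for which $U_i(t)=u_i(t;t,\mathrm{id})$.

\paragraph{Competitive Benchmark.} Under Assumption~\ref{ass:het} we use the following existence result. A binding reserve corresponds to Lebrun's case of voluntary bidding with mass points at the lowest value.

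\begin{fact}[{\citealp{le99,le06}}]\label{fact:bne}
Under Assumption~\ref{ass:het}, the auction without a ring has a Bayes--Nash equilibrium of the following form. There are $\bh\in(\ell,\vh)$ and continuous, strictly increasing functions $\varphi_i:[\ell,\bh]\to[\ell,\vh]$, of class $C^1$ on $(\ell,\bh]$, such that $\varphi_i(\bh)=\vh$ for all $i$ and $\varphi_i(\ell)=\ell$ for all but at most one $i$. Values below $r$ abstain. For $c\in(\ell,\bh]$, bidder $i$ bids $c$ when his value is $\varphi_i(c)$, his margin $m_i(c):=\varphi_i(c)-c$ is positive, and
\begin{equation}\label{eq:foc}
\frac1{m_i}=\sum_{j\ne i}\rho_j,\qquad\text{where } G_j:=F_j\circ\varphi_j\text{ and }\rho_j:=G_j'/G_j .
\end{equation}
\end{fact}

Under Assumption~\ref{ass:sym} the benchmark is explicit. Let $v_q:=\inf\{x:F(x)\ge q\}$ for $q\in(0,1]$, so that $v_q\le x$ if and only if $q\le F(x)$, and let $q_0:=F(\ell)<1$. Define
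\[
U^*(v):=\int_\ell^{\max\{v,\ell\}}F(x)^{N-1}dx,\qquad
\beta(q):=\begin{cases}\ell&\text{if }q\le q_0,\\ v_q-U^*(v_q)/q^{N-1}&\text{if }q>q_0.\end{cases}
\]
In the usual symmetric equilibrium, bidder $i$ has a uniform quantile $Q_i$ with $V_i=v_{Q_i}$, drawn at random within atoms. He abstains if $V_i<r$ and otherwise bids $\beta(Q_i)$, earning $U^*(V_i)$. Under either assumption, $U_i^*$ and $H^*$ denote the interim payoffs and the price distribution function of the benchmark.

\section{Equilibrium Concept}\label{sec:eq}

A ring is self-enforcing if no bidder gains by lying, by disobeying, or by doing both.

\begin{definition}[Stable Ring]\label{def:stable}
A ring mechanism on $\mathcal B_\Delta$, $\Delta\ge0$, is \emph{$\delta$-stable} if
\[
\E\bigl[W_i(V_i)-U_i(V_i)+\tau_i(V_i)\bigr]\le\delta\qquad\text{for every }i\in\mathcal N .
\]
A $0$-stable mechanism on $\mathcal B_0$ is called \emph{stable}.
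\end{definition}

The integrand is nonnegative, so stability means that almost every type best responds by being truthful and obedient.

\begin{observation}
Definition~\ref{def:stable} covers a ring that contains only some bidders and faces best-responding outsiders. Charge the outsiders nothing, and recommend to each his equilibrium bid as a function of his own report. Several competing rings are covered in the same way. By the revelation principle \citep{my82}, so is any pre-auction protocol of messages and payments. If members learn more than their recommendation, such as their realized fee, they only have more deviations.
\end{observation}

We use one family of deviations. Suppose that bidder $i$, with value $v$, raises every recommendation of at most $c$ to just above $c$. He then wins whenever the price would have been at most $c$, so his gain over obedience is
\[
g_i(v,c):=(v-c)\ind{P\le c}-(v-P)\ind{w=i,\,P\le c}.
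\]
We let type $v$ do this after each report $t\le v$, and let each type $t>v$ do it after a truthful report. Averaging over $t\sim F_i$ gives a condition on the outcome.

\begin{definition}[Floor-Proof Outcome]\label{def:floor}
An outcome is \emph{floor-proof} if there are $1$-Lipschitz functions $W_i:[0,1]\to[0,1]$ such that the \emph{implied fees} $T_i:=U_i(V_i)-W_i(V_i)$ are almost surely nonnegative and, for all $i$ and all $r\le c<v\le1$,
\begin{equation}\label{eq:slack}
S_i(v,c):=\E\bigl[W_i(v)+T_i-(v-P)\ind{w=i};\,V_i\le v\bigr]-\E\,g_i(v,c)\ \ge\ 0 .
\end{equation}
\end{definition}

The next two lemmas contain everything we need about incentives. Proofs not given in the main text are in Appendix~\ref{app}.

\begin{lemma}\label{lem:floor}
For a $\delta$-stable mechanism on $\mathcal B_\Delta$, with $W_i$ its best net payoffs, $\E\max\{-T_i,0\}\le\delta$ and $S_i(v,c)\ge-\Delta-\delta$ for all $r\le c<v\le 1$. The outcome of a stable mechanism is floor-proof, with $T_i=\tau_i(V_i)$ almost surely.
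\end{lemma}

\begin{lemma}[Lowest Price]\label{lem:low}
Consider a floor-proof outcome and let $\Gamma(v,c):=(N-1)(v-c)H(c)-I(c)$. Then:
\begin{enumerate}[label=(\roman*)]
\item For $r\le c<v\le1$, we have $\sum_iS_i(v,c)=R(v)-\Gamma(v,c)$, where $R(v)$ does not depend on $c$, and $\Gamma(v,c)\le R(v)\le\sum_i\E(v-V_i)^+$.
\item Almost surely, $P\ge\ell$, and $V_w\ge\ell$ if $w\ne0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Summing the gains gives
\begin{equation}\label{eq:sumg}
\sum_i\E\,g_i(v,c)=N(v-c)H(c)-\E[v-P;\,w\ne0,\,P\le c]=\Gamma(v,c)+(v-r)\PP(w=0).
\end{equation}
Given $V_i=t\le v$, the first integrand in \eqref{eq:slack} has conditional mean
\begin{equation}\label{eq:cond}
W_i(v)-W_i(t)-(v-t)X_i(t),
\end{equation}
which is at most $v-t$. This proves (i).

For (ii), suppose that the lowest price $p$ in the support of $P$ is below $\ell$. Then $\ell=\vl$. For $c\in(p,\vl)$, part (i) with $v=\vl$ gives
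\[
(N-1)(\vl-c)H(c)\le I(c)\le(c-p)H(c).
\]
Since $H(c)>0$, letting $c\downarrow p$ yields a contradiction. Finally, almost every $t<\ell$ satisfies $0\le W_i(t)\le U_i(t)\le(t-\ell)X_i(t)$, so $X_i(t)=0$.
\end{proof}

\subsection{Heterogeneous Bidders}\label{sec:het}

Throughout this subsection, Assumption~\ref{ass:het} holds and a floor-proof outcome is fixed. For $c\in(\ell,\bh]$, define
\[
Y_i(c):=\PP(w=i,\,V_i\le\varphi_i(c)),\qquad Y:=\PP(w=0)+\sum_iY_i,\qquad G:=\prod_iG_i .
\]
If $V_j\le\varphi_j(c)$ for all $j$, then $w=0$ or $V_w\le\varphi_w(c)$. Hence $Y\ge G$, and the excess measures misallocation relative to the benchmark. Pricing errors and fees are measured by
\begin{align*}
A_i(c):={}&\E[(c-P)^+;\,w=i,\,V_i>\varphi_i(c)]+\E[(P-c)^+;\,w=i,\,V_i\le\varphi_i(c)]\\
&+\E[T_i;\,V_i\le\varphi_i(c)]\ \ge\ 0 .
\end{align*}
The first two terms count sales in which the price and the winner's competitive bid lie on opposite sides of $c$.

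\begin{definition}[Collusion Potential]
For $c\in(\ell,\bh]$, let
\[
z_i:=\frac{A_i}{m_iG}\qquad\text{and}\qquad\Phi:=\sum_iz_i-\Bigl(\frac YG-1\Bigr).
\]
\end{definition}

\begin{lemma}\label{lem:pot}
The functions $z_i$ and $\Phi$ are locally Lipschitz on $(\ell,\bh]$, and almost everywhere
\[
\Phi'\le-\sum_i\frac{\varphi_i'}{m_i}\,z_i .
\]
Moreover, $A_i(c)\le I(c)+\bar f\,m_i(c)^2/2$, where $\bar f:=\max_i\max f_i$.
\end{lemma}

Thus a distortion at any price raises the potential at all lower prices. To exploit this, we need the behavior of the benchmark near $\ell$.

\begin{lemma}\label{lem:bench}
As $c\downarrow\ell$: (i) $m_i(c)\to0$ for every $i$; (ii) if $r>\vl$, then $\liminf\,(c-\ell)\sum_i1/m_i(c)=0$; (iii) if $r\le\vl$, then $m_i(c)/(c-\ell)\to1/(N-1)$ and $\varphi_i'(c)\to N/(N-1)$ for every $i$.
\end{lemma}

\begin{theorem}[No Collusion among Heterogeneous Bidders]\label{thm:het}
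Under Assumption~\ref{ass:het}, in every floor-proof outcome, and hence under every stable ring, the winner and the price are almost surely those of the equilibrium in Fact~\ref{fact:bne}, and $T_i=0$ almost surely for every $i$.
\end{theorem}
\begin{proof}
Since $Y(\bh)=G(\bh)=1$, we have $\Phi(\bh)\ge0$. By Lemma~\ref{lem:pot}, $\Phi$ is nonincreasing, so $0\le\Phi\le\sum_iz_i$. Write $x:=c-\ell$. Lemma~\ref{lem:low}(ii) gives $I(c)\le xH(c)$. We first show that $\Phi\equiv0$.
\begin{enumerate}
\item Case $r>\vl$: Here $G\ge\prod_iF_i(r)>0$, so $\Phi$ is at most a constant times $\sum_i(x/m_i+m_i)$. By Lemma~\ref{lem:bench}(i)--(ii), $\liminf_{c\downarrow\ell}\Phi(c)=0$. Monotonicity gives $\Phi\equiv0$.
\item Case $r\le\vl$: For small $x$, Lemma~\ref{lem:low}(i) with $v=\ell+3x$ gives
\[
I(c)\le xH(c)\le\Gamma(\ell+3x,c)\le\tfrac92N\bar fx^2 .
\]
By Lemma~\ref{lem:bench}(iii), $m_i$ is of exact order $x$ and $G$ is of exact order $x^N$. Hence $A_i=O(x^2)$ and $\Phi=O(x^{1-N})$. The same lemma gives $x\varphi_i'/m_i\to N$, so $\Phi'\le-(N-\frac12)\Phi/x$ almost everywhere near $\ell$. Thus $x^{N-1/2}\Phi$ is nonnegative and nonincreasing near $\ell$, and it tends to zero as $x\downarrow0$. So $\Phi$ vanishes near $\ell$, and by monotonicity everywhere.
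\end{enumerate}
Lemma~\ref{lem:pot} now gives $\varphi_i'z_i=0$ almost everywhere. The open set $\{\varphi_i'>0\}$ is dense and $z_i$ is continuous, so $A_i\equiv0$. Then $\Phi\equiv0$ gives $Y\equiv G$.

From $A_i(\bh)=0$ we get $T_i=0$ and $P\le\bh$ almost surely. By Lemma~\ref{lem:bench}(i), the competitive bid $\beta_i:=\varphi_i^{-1}$ is defined on all of $[\ell,\vh]$. On $\{w=i\}$, both $P$ and $\beta_i(V_i)$ lie in $[\ell,\bh]$. Since $A_i\equiv0$, almost surely no rational number lies strictly between them, so $P=\beta_i(V_i)$.

Finally, $Y\equiv G$ implies that almost surely, for every rational $c\in(\ell,\bh)$, if $w=0$ or $V_w\le\varphi_w(c)$, then $V_j\le\varphi_j(c)$ for all $j$. So the item is unsold only if no value exceeds $\ell$, and otherwise the winner has the highest competitive bid. Ties among competitive bids have probability zero.
\end{proof}

\subsection{Arbitrary Symmetric Distributions}\label{sec:sym}

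With symmetric bidders, the argument needs no regularity.

\begin{theorem}[No Collusion among Symmetric Bidders]\label{thm:sym}
Under Assumption~\ref{ass:sym}, every floor-proof outcome, and hence the outcome of every stable ring, has the following properties:
\begin{enumerate}[label=(\roman*)]
\item Almost surely, if $\max_iV_i>r$, then a bidder with the highest value wins.
\item The price distribution is competitive: $H=H^*$.
\item $U_i(V_i)=U^*(V_i)$ and $T_i=0$ almost surely for every $i$.
\end{enumerate}
If $F$ is atomless, then moreover $P=\beta(F(\max_iV_i))$ almost surely.
\end{theorem}
\begin{proof}[Proof sketch]
In quantile coordinates, the computation behind Lemma~\ref{lem:pot} integrates to an identity. It equates a boundary term at the lowest price with a sum of three nonnegative terms: pricing errors and fees, slack in \eqref{eq:slack}, and misallocation. Lemma~\ref{lem:low} and Jensen's inequality show that the boundary term vanishes. Hence \eqref{eq:slack} binds along the competitive bid function, and the resulting first-order condition determines $H$. Appendix~\ref{app} has the complete argument.
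\end{proof}

\begin{corollary}[Rings Gain Nothing]
Under either assumption, consider a stable mechanism and a set of bidders whose original fees have a nonnegative expected sum. Their total expected payoff, net of these fees, is at most their total payoff in the competitive benchmark.
\end{corollary}
\begin{proof}
By Theorems~\ref{thm:het} and~\ref{thm:sym}, each bidder's expected auction payoff is $\E\,U_i^*(V_i)$.
\end{proof}

\paragraph{Beyond Independent Values.} Independence cannot be dropped. The following example combines signals in the spirit of \citet{av15} with the side bets of \citet{cm88}. Take two bidders with values in $\{0,1\}$ and $r=0$. Let the profiles $(1,1),(1,0),(0,1),(0,0)$ have positive probabilities $a,b,b,d$, with $ad\ne b^2$. In the symmetric equilibrium without a ring, a high type earns $b/(a+b)$.

Let $\eta:=2b/(a+2b)$. The ring tells low reporters to abstain and picks a leader uniformly among the high reporters. The leader's bid has distribution function $\eta/(1-c)$ on $[0,1-\eta]$. The other high reporter, if there is one, bids independently with distribution function $\eta c/((1-\eta)(1-c))$ on the same interval. A leader believes that he is alone with probability $\eta$. Hence, in either role, the recommended bids earn a high type $\eta$, and no bid earns more.

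The two types hold different beliefs about the rival. So for each report $t$ there is a fee, depending on the rival's report, with mean $0$ for type $t$ and mean $1$ for the other type. These fees make lying unprofitable and have mean zero in equilibrium. High types now earn $\eta>b/(a+b)$, however weak the correlation.

\section{Bid Increments and Learning}\label{sec:grid}

Actual auctions have bid increments, and members may tolerate small losses. We show that neither helps a ring by much. Fix $N$, $r$ and value distributions satisfying either assumption. For a ring mechanism, let
\[
\Err(\pi,\tau):=\int_r^1|H-H^*|+\sum_i\E\bigl|U_i(V_i)-U_i^*(V_i)\bigr|+\sum_i\E\,\tau_i(V_i),
\]
and let $\varepsilon_{\Delta,\delta}$ be its supremum over all $\delta$-stable mechanisms on $\mathcal B_\Delta$.

\begin{theorem}[Approximately Stable Rings]\label{thm:grid}
$\varepsilon_{\Delta,\delta}\to0$ as $(\Delta,\delta)\to(0,0)$.
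\end{theorem}
\begin{proof}[Proof sketch]
Limits of mechanisms are awkward, because distinct bids can merge into ties. An outcome records the winner, and Definition~\ref{def:floor} refers to the outcome alone. By Lemma~\ref{lem:floor}, every limit of outcomes is floor-proof, so Theorems~\ref{thm:het} and~\ref{thm:sym} apply. Appendix~\ref{app} has the details.
\end{proof}

Now repeat the auction on $\mathcal B_\Delta$, $\Delta>0$, with fresh values and no ring. In round $k$, bidder $i$ chooses from past observations a kernel $s_{k,i}$ from values to actions. His \emph{untruthful swap regret} \citep{fu23} after $K$ rounds is the supremum, over Borel maps $\psi$ and $\sigma$, of his average expected gain from drawing $b\sim s_{k,i}(\cdot\mid\psi(v))$ and playing $\sigma(v,b)$ when his value is $v$. Let $\bar\pi_K(\cdot\mid v_1,\dots,v_N):=\frac1K\sum_{k\le K}\E\bigotimes_is_{k,i}(\cdot\mid v_i)$.

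\begin{corollary}[Learning]\label{cor:learn}
If the limit superior of each bidder's untruthful swap regret is less than $2\Delta$, then $\limsup_K\Err(\bar\pi_K,0)\le\varepsilon_{\Delta,2\Delta}$, which tends to zero with $\Delta$.
\end{corollary}
\begin{proof}
View $\bar\pi_K$ as a mechanism without fees. Each map $v\mapsto u_i(v;t,\sigma)$ is $1$-Lipschitz, so choices of $(t,\sigma)$ that are piecewise constant in $v$ approximate $W_i$ uniformly. Hence $\E[W_i(V_i)-U_i(V_i)]$ is at most bidder $i$'s regret, and $\bar\pi_K$ is $2\Delta$-stable for large $K$.
\end{proof}

The full-information algorithm of \citet{fu23} has vanishing untruthful swap regret for finite type sets. Rounding values down to multiples of $\Delta$ adds at most $\Delta$ to the regret, so it meets the hypothesis.

\section{Conclusion and Future Work}

In two standard models of independent private values, a ring that cannot enforce bids has no effect on prices or auction payoffs at a first-price auction, whatever it communicates and whatever it pays before the auction. Within these models, a successful cartel must have an instrument that reacts to what happens at the auction, such as a penalty, a payment by the winner, or future play.

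Three questions remain. We do not treat heterogeneous bidders with different supports or irregular distributions; with different lower endpoints, the lowest type of a strong bidder can earn a rent, and our boundary argument does not apply. Theorem~\ref{thm:grid} gives no rate. Finally, our correlated example uses large side bets, and it would be useful to know how much a ring can gain under weak correlation when fees are bounded.

\appendix
\section{Appendix: Omitted Proofs}\label{app}

\subsection{Proofs of Section~\ref{sec:eq}}

\begin{proof}[Proof of Lemma~\ref{lem:floor}]
Let $e_i(t):=W_i(t)-U_i(t)+\tau_i(t)\ge0$. Then $\E\,e_i(V_i)\le\delta$ and $T_i=\tau_i(V_i)-e_i(V_i)$. Since $\tau_i\ge0$, the claims about $T_i$ follow.

Fix $r\le c<v\le1$. If $\Delta>0$, let $c'$ be the smallest grid point above $c$. If $\Delta=0$, take any $c'\in(c,v)$. Compare $\sigma(b):=\max\{b,c'\}$ with obedience for a value $x\in[v,1]$. Let $b_i$ be the recommendation and $(w,P)$ the obedient result.
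\begin{enumerate}
\item Case $P<c'$: The deviator is the only highest bidder, and he gains $(x-c')-(x-P)\ind{w=i}$.
\item Case $P\ge c'$ and $b_i\ge c'$: Nothing changes.
\item Case $P\ge c'>b_i$: Obedience earns $0$, and the deviation earns $0$ or $x-c'\ge-\Delta$.
\end{enumerate}
If $\Delta>0$, then $\{P<c'\}=\{P\le c\}$ and $c'\le c+\Delta$. If $\Delta=0$, let $c'\downarrow c$ and use bounded convergence. Either way, for every report $t$,
\[
W_i(x)+\tau_i(t)\ge\E\bigl[(x-P)\ind{w=i}+g_i(x,c)\mid V_i=t\bigr]-\Delta .
\]
For $t\le v$, use this with $x=v$. For $t>v$, use it with $x=t$. Since $g_i(t,c)-g_i(v,c)=(t-v)\ind{w\ne i,\,P\le c}\ge0$, the latter gives $e_i(t)\ge\E[g_i(v,c)\mid V_i=t]-\Delta$. Integrating both bounds against $F_i$ and substituting $\tau_i(V_i)=T_i+e_i(V_i)$ gives $S_i(v,c)+\E\,e_i(V_i)\ge-\Delta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pot}]
Since $(P-c)^+=(c-P)^+-(c-P)$,
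\begin{align}
A_i&=\E[(c-P)^+;\,w=i]-\E[c-P;\,w=i,\,V_i\le\varphi_i]+\E[T_i;\,V_i\le\varphi_i]\label{eq:A1}\\
&=\int_r^cH_i+\int_{\vl}^{\varphi_i(c)}\bigl((t-c)X_i(t)-W_i(t)\bigr)f_i(t)\,dt,\label{eq:A2}
\end{align}
where the second line uses the definition of $T_i$. The bound on $A_i$ follows from \eqref{eq:A2}, because $H_i\le H$, $W_i\ge0$ and $(t-c)X_i(t)\le(t-c)^+$.

We also have $Y_i=\int_{\vl}^{\varphi_i(c)}X_if_i$. The substitution $t=\varphi_i(s)$ shows that $Y_i$ and $A_i$ are locally Lipschitz, hence so are $z_i$ and $\Phi$. It also gives, almost everywhere, $Y_i'=X_i(\varphi_i)G_i'$ and
\begin{equation}\label{eq:dA}
A_i'=H_i-Y_i+m_iY_i'-\rho_iG_iW_i(\varphi_i).
\end{equation}
Next, take $v=\varphi_i(c)$ in \eqref{eq:slack} and write $v-P=m_i+(c-P)$. By \eqref{eq:A1},
\begin{equation}\label{eq:SA}
0\le S_i(\varphi_i,c)=G_iW_i(\varphi_i)+A_i-m_i(Y_i+H-H_i).
\end{equation}
Let $\rho:=\sum_j\rho_j=G'/G$, so that \eqref{eq:foc} reads $1/m_i=\rho-\rho_i$. Since $\rho_i\ge0$, combining \eqref{eq:dA} and \eqref{eq:SA} gives
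\[
\frac{A_i'-\rho_iA_i}{m_i}\le(\rho-\rho_i)(H_i-Y_i)+Y_i'-\rho_i(Y_i+H-H_i)=Y_i'+\rho(H_i-Y_i)-\rho_iH .
\]
Now $\sum_i(H_i-Y_i)=H-Y$, so the price distribution cancels when we sum over $i$:
\[
\sum_i\frac{A_i'-\rho_iA_i}{m_iG}\le\frac{Y'-\rho Y}{G}=\Bigl(\frac YG\Bigr)'.
\]
Finally, $(m_iG)'/(m_iG)=(\varphi_i'-1)/m_i+\rho=\varphi_i'/m_i+\rho_i$. Hence the $i$th summand on the left equals $z_i'+(\varphi_i'/m_i)z_i$, which proves the inequality for $\Phi'$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bench}]
For (i), suppose that, say, $\varphi_1(\ell)>\ell$. Then $G_1(\ell)>0$, and $1/m_1$ is bounded. By \eqref{eq:foc}, each $\rho_j$ with $j\ne1$ is bounded, so $G_j(\ell)>0$ as well. Hence all $\rho_j$, including $\rho_1$, are integrable on $(\ell,\bh]$, and so is $1/m_2$. However, $\varphi_2(\ell)=\ell$ and $\varphi_2'=\rho_2G_2/f_2(\varphi_2)$ is bounded. Thus $m_2=O(c-\ell)$, a contradiction.

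For (ii), $G_j(\ell)=F_j(r)>0$ for all $j$. So every $\rho_j$ is integrable, and by \eqref{eq:foc} so is $\sum_i1/m_i$. The claim follows because $1/(c-\ell)$ is not integrable.

For (iii), translate values and bids so that $\ell=\vl=0$. We first show that $\varphi_i/\varphi_j\to1$ for $i\ne j$. By (i) and the continuity of the densities,
\[
L(c):=\log\frac{G_i(c)f_j(0)}{G_j(c)f_i(0)}=\log\frac{\varphi_i(c)}{\varphi_j(c)}+o(1),
\qquad
L'=\rho_i-\rho_j=\frac{\varphi_i-\varphi_j}{m_im_j}.
\]
Fix $\eta>0$, and choose $c_0$ so that the $o(1)$ term is at most $\eta$ on $(0,c_0]$. At any point of this interval where $L>2\eta$, we have $\varphi_j<e^{-\eta}\varphi_i$. Since $m_i\le\varphi_i$, at such a point
\[
L'\ge\frac{1-e^{-\eta}}{m_j}\ge(1-e^{-\eta})\rho_i,
\]
and in particular $L'>0$. So if $L>2\eta$ at some point, this persists up to $c_0$. If $\limsup_{c\downarrow0}L>2\eta$, then $L>2\eta$ on all of $(0,c_0]$, and
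\[
L(c_0)-L(c)\ge(1-e^{-\eta})\log\frac{G_i(c_0)}{G_i(c)}\to\infty\qquad\text{as }c\downarrow0,
\]
which contradicts $L>2\eta$. Hence $\limsup L\le0$. Exchanging $i$ and $j$ gives $\varphi_i/\varphi_j\to1$.

It follows that $G_{-i}:=\prod_{j\ne i}G_j\sim\kappa\varphi_i^{N-1}$, where $\kappa:=\prod_{j\ne i}f_j(0)$. By \eqref{eq:foc}, $(m_iG_{-i})'=G_{-i}\varphi_i'$. Integrating from $0$ gives $m_iG_{-i}\sim\kappa\varphi_i^N/N$, so $m_i\sim\varphi_i/N$. Since $\varphi_i=c+m_i$, we obtain $m_i\sim c/(N-1)$. Finally, \eqref{eq:foc} gives $\rho_i=\frac1{N-1}\sum_k1/m_k-1/m_i$, so $c\rho_i\to1$. Therefore $\varphi_i'=\rho_iF_i(\varphi_i)/f_i(\varphi_i)\sim\varphi_i/c\to N/(N-1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
\emph{Quantile coordinates.} For $q\in(q_0,1]$, let $m(q):=v_q-\beta(q)=U^*(v_q)/q^{N-1}$. This is positive and locally bounded away from zero. By Fubini's theorem,
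\[
\beta(q)=\ell+q^{1-N}\int_{q_0}^q(v_s-\ell)(N-1)s^{N-2}\,ds .
\]
So $\beta$ is locally Lipschitz on $(q_0,1]$, with $\beta'=(N-1)m/q$ almost everywhere. It is therefore strictly increasing there, with a locally Lipschitz inverse. If $q_0=0$, then $\ell=\vl$ and $v_q\to\ell$ as $q\downarrow0$. In all cases, $\beta(q)\to\ell$ as $q\downarrow q_0$. Put $\bh:=\beta(1)$.

Let $Q_i:=F(V_i-)+\xi_i\,(F(V_i)-F(V_i-))$, where the $\xi_i$ are independent uniform variables, independent of the outcome. The $Q_i$ are independent and uniform, and $V_i=v_{Q_i}$ almost surely. Given $V_i$, the variable $Q_i$ is independent of $(w,P)$. Let $Q:=Q_w$ if $w\ne0$ and $Q:=0$ otherwise, and define
\[
y(q):=\PP(Q\le q)=\PP(w=0)+\sum_i\int_0^qX_i(v_s)\,ds,\qquad D(q):=\frac{y(q)}{q^N}-1 .
\]
Then $D\ge0$, $D(1)=0$, and $D$ is locally Lipschitz on $(0,1]$. For $q\in(q_0,1]$, with $c:=\beta(q)$, define
\begin{align}
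A(q)&:=\E[(c-P)^+;\,Q>q]+\E[(P-c)^+;\,Q\le q]+\sum_i\E[T_i;\,Q_i\le q]\ \ge\ 0.\notag\\
\intertext{As in \eqref{eq:A1} and \eqref{eq:A2},}
A(q)&=I(c)-\E[c-P;\,Q\le q]+\sum_i\E[T_i;\,Q_i\le q]\label{eq:B1}\\
&=I(c)+(r-c)\PP(w=0)+\sum_i\int_0^q\bigl((v_s-c)X_i(v_s)-W_i(v_s)\bigr)ds .\label{eq:B2}
\end{align}

\emph{An identity.} Let $h:=H\circ\beta$. By \eqref{eq:B2}, $A$ is locally Lipschitz, and almost everywhere
\begin{equation}\label{eq:dB}
A'=\beta'(h-y)+my'-\sum_iW_i(v_q).
\end{equation}
Expression \eqref{eq:cond} vanishes at $t=v$, and the events $\{V_i\le v_q\}$ and $\{Q_i\le q\}$ differ only within $\{V_i=v_q\}$. Hence
\begin{equation}\label{eq:Sq}
S_i(v_q,c)=qW_i(v_q)+\E[T_i;\,Q_i\le q]-\E[v_q-P;\,w=i,\,Q\le q]-\E\,g_i(v_q,c).
\end{equation}
Summing over $i$ and using \eqref{eq:sumg} and \eqref{eq:B1},
\begin{equation}\label{eq:Sbar}
0\le\bar S(q):=\sum_iS_i(v_q,\beta(q))=q\sum_iW_i(v_q)+A-m\bigl(y+(N-1)h\bigr).
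\end{equation}
Eliminate $\sum_iW_i(v_q)$ between \eqref{eq:dB} and \eqref{eq:Sbar}. Since $\beta'=(N-1)m/q$, the terms in $h$ cancel:
\[
\Bigl(\frac Aq\Bigr)'=\frac mq\Bigl(y'-\frac{Ny}q\Bigr)-\frac{\bar S}{q^2}=U^*(v_q)D'-\frac{\bar S}{q^2}.
\]
Integrate over $[\epsilon,q]\subset(q_0,1]$. By Fubini's theorem and the equivalence of $x<v_s$ and $F(x)<s$,
\begin{equation}\label{eq:id}
\frac{A(q)}q+\int_\epsilon^q\frac{\bar S(s)}{s^2}\,ds+\int_\ell^{v_q}F(x)^{N-1}D\bigl(\max\{\epsilon,F(x)\}\bigr)dx=\frac{A(\epsilon)}\epsilon+U^*(v_q)D(q).
\end{equation}

\emph{The boundary term.} We claim that $A(\epsilon)/\epsilon\to0$ as $\epsilon\downarrow q_0$. By \eqref{eq:B2},
\[
A(\epsilon)\le I(\beta(\epsilon))+N\int_{q_0}^\epsilon(v_s-\ell)\,ds .
\]
If $q_0>0$, the claim follows from $I(\beta(\epsilon))\le\beta(\epsilon)-\ell\to0$. Suppose that $q_0=0$, and put $v:=v_\epsilon$ and $C:=\sum_i\E(v-V_i)^+=N\int_\ell^vF$. By Lemma~\ref{lem:low}, the function $J:=I+C$ satisfies $J(\ell)=C$ and $(N-1)(v-c)J'(c)\le J(c)$ for almost every $c\in(\ell,v)$. So $J(c)(v-c)^{1/(N-1)}$ is nonincreasing, which gives
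\[
I(\beta(\epsilon))\le C\Bigl(\frac{v-\ell}{m(\epsilon)}\Bigr)^{1/(N-1)} .
\]
By Jensen's inequality,
\[
\frac{C}{N(v-\ell)}\le\Bigl(\frac{U^*(v)}{v-\ell}\Bigr)^{1/(N-1)}=\epsilon\Bigl(\frac{m(\epsilon)}{v-\ell}\Bigr)^{1/(N-1)} .
\]
Together these give $I(\beta(\epsilon))\le N\epsilon(v-\ell)$. Hence $A(\epsilon)/\epsilon\le2N(v_\epsilon-\ell)\to0$.

Take $q=1$ in \eqref{eq:id} and let $\epsilon\downarrow q_0$. All terms on the left are nonnegative, so $A(1)=0$ and $\bar S=0$ almost everywhere. By Fatou's lemma, $D(F(x))=0$ for almost every $x\in(\ell,\vh)$. By right-continuity and $D(1)=0$, this holds for all $x\in(\ell,\vh]$. For general $q$, \eqref{eq:id} gives $A(q)\le qU^*(v_q)D(q)$, so
\begin{equation}\label{eq:Azero}
A(F(x))=0\qquad\text{whenever }x\in(\ell,\vh]\text{ and }F(x)>q_0 .
\end{equation}
Also, $A(1)=0$ gives $T_i=0$ almost surely and $H(\bh)=1$.

\emph{Proof of (i).} For $x>\ell$, the event $\{\max_iV_i\le x\}$ is contained in $\{w=0\text{ or }V_w\le x\}$. Their probabilities are $F(x)^N$ and $y(F(x))$, which are equal. Letting $x$ range over the rationals shows that a highest-value bidder almost surely wins when $\max_iV_i>\ell$. If instead $r<\max_iV_i\le\ell$, then all values equal $\ell$, and the item is sold because $P\ge\ell>r$.

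\emph{Proof of (ii).} Call $c=\beta(q)$ \emph{tight} if $q>q_0$ and $\bar S(q)=0$. Almost every $c\in(\ell,\bh)$ is tight. By Lemma~\ref{lem:low}(i), a tight $c$ maximizes $\Gamma(v_q,\cdot)$ on $[r,v_q)$. For $c<c'\le c+m(q)/2$, the inequality $\Gamma(v_q,c')\le\Gamma(v_q,c)$ gives
\[
(N-1)(v_q-c')\bigl(H(c')-H(c)\bigr)\le(N-1)(c'-c)H(c)+I(c')-I(c)\le N(c'-c),
\]
so $H(c')-H(c)\le4(c'-c)/m(q)$. Tight points are dense and $H$ is monotone, so $H$ is locally Lipschitz on $(\ell,\bh]$. At a tight point where $H$ is differentiable, the first-order condition reads $(N-1)m(q)H'(c)=NH(c)$. Hence $h$ is locally Lipschitz on $(q_0,1]$, with $h'=Nh/q$ almost everywhere and $h(1)=1$. So $H(\beta(q))=q^N$ on $(q_0,1]$. Together with $P\ge\ell$, this shows that $P$ has the law of $\beta(\max_iQ_i)$, the competitive price.

\emph{Proof of (iii).} By \eqref{eq:Sbar} and the left-continuity of $q\mapsto v_q$, the function $\bar S$ is left-continuous. It therefore vanishes on all of $(q_0,1]$, and so does each $S_i(v_q,\beta(q))$. For $F$-almost every $v>\ell$, the quantile $q:=F(v)$ satisfies $v_q=v$, and hence $q>q_0$. By \eqref{eq:Azero}, $A(q)=0$. Since $P$ has no atom at $c=\beta(q)$, the events $\{Q\le q\}$ and $\{P\le c\}$ coincide almost surely. So \eqref{eq:Sq} reduces to $0=qW_i(v)-m(q)q^N$, that is, $W_i(v)=U^*(v)$. For almost every $v\le\ell$, we have $0\le W_i(v)\le U_i(v)\le0$, because $P\ge\ell$. Since $T_i=0$, this proves (iii).

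If $F$ is atomless, then $F$ takes every value in $(q_0,1]$, so $D\equiv0$ and $A\equiv0$ on this interval. For rational $q\in(q_0,1]$, the events $\{\max_iQ_i\le q\}$, $\{Q\le q\}$ and $\{P\le\beta(q)\}$ then coincide almost surely. Hence $P=\beta(\max_iQ_i)=\beta(F(\max_iV_i))$ almost surely.
\end{proof}

\subsection{Proofs of Section~\ref{sec:grid}}

\begin{proof}[Proof of Theorem~\ref{thm:grid}]
Let $(\pi^k,\tau^k)$ be $\delta_k$-stable on $\mathcal B_{\Delta_k}$, with $\Delta_k,\delta_k\to0$. It suffices to find a subsequence along which $\Err(\pi^k,\tau^k)\to0$. The outcomes $\mu_k$ are laws on the compact space $[0,1]^N\times\{0,\dots,N\}\times[r,1]$, and the functions $W_i^k:[0,1]\to[0,1]$ are $1$-Lipschitz. Pass to a subsequence along which $\mu_k\to\mu$ weakly and $W_i^k\to W_i$ uniformly. Then $\mu$ is an outcome. Define $T_i$ and $S_i$ from $\mu$ and $W_i$.

The law of $V_i$ does not depend on $k$. Hence, for every Borel set $E$ and every continuous function $Z$ of $(V_1,\dots,V_N,w,P)$,
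\[
\E_{\mu_k}[Z;\,V_i\in E]\to\E_\mu[Z;\,V_i\in E],
\]
as one sees by approximating $\mathbb I_E$ by continuous functions in $L^1(F_i)$. In particular,
\begin{equation}\label{eq:Tlim}
\E[T_i^k;\,V_i\in E]=\E_{\mu_k}\bigl[(V_i-P)\ind{w=i}-W_i^k(V_i);\,V_i\in E\bigr]\to\E[T_i;\,V_i\in E].
\end{equation}
By Lemma~\ref{lem:floor}, the left side is at least $-\delta_k$. So $T_i\ge0$ almost surely.

If $c$ is not an atom of $P$ under $\mu$, then $g_i(v,c)$ is $\mu$-almost surely continuous, so $S_i^k(v,c)\to S_i(v,c)$. Lemma~\ref{lem:floor} then gives $S_i(v,c)\ge0$ for all such $c\in[r,v)$. Right-continuity in $c$ extends this to every $c\in[r,v)$. Thus $\mu$ is floor-proof.

By Theorem~\ref{thm:het} or Theorem~\ref{thm:sym}, $\mu$ has price distribution $H^*$, and almost surely $T_i=0$ and $W_i(V_i)=U_i^*(V_i)$. Weak convergence gives $\int_r^1|H^k-H^*|\to0$. By Lemma~\ref{lem:floor} and \eqref{eq:Tlim}, $\E|T_i^k|\le\E\,T_i^k+2\delta_k\to0$. Hence $U_i^k(V_i)=W_i^k(V_i)+T_i^k$ converges to $U_i^*(V_i)$ in $L^1$. Finally, $0\le\E\,\tau_i^k(V_i)\le\E\,T_i^k+\delta_k\to0$.
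\end{proof}

\end{document}
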